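# A Torelli theorem for quantizations of conical symplectic singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a filtered quantization of a conical symplectic singularity, regarded as an abstract algebra, determines the singularity and the quantization parameter. Its module category determines the singularity, and determines the parameter up to an integral translation. We assume neither that the parameter is generic nor that a symplectic resolution exists. As an application we classify, up to isomorphism and up to Morita equivalence, the minimal primitive quotients of all semisimple enveloping algebras and the quantizations of all nilpotent Slodowy slices.

## 1. Introduction

Isomorphisms and Morita equivalences are $\mathbb C$-linear. A *conical symplectic singularity* is an affine variety $X$ with symplectic singularities and a positive grading of $\mathbb C[X]$ in which the bracket has degree $-d<0$. A *filtered quantization* of $X$ is a filtered algebra $A$ with a graded Poisson isomorphism $\operatorname{gr}A\cong\mathbb C[X]$.

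Losev [Lo1] classified filtered quantizations by their *period*. Ambrosio, Carnovale, Esposito and Topley [ACET] showed that for almost all nilpotent Slodowy slices they are the central quotients of finite $W$-algebras. These results classify algebras together with a filtration. The filtration is far from canonical, since the automorphism groups are often infinite-dimensional. The basic remaining question is whether the algebra alone, or its module category, determines $X$ and the period.

### Previous results

- For minimal primitive quotients of $U(\mathfrak{sl}_2)$, Dixmier [Di] solved the isomorphism problem and Hodges [Ho] solved the Morita problem. In higher rank, Polo [Po] studied the recovery of the Dynkin diagram.
- For Kleinian singularities, the isomorphism problem was solved in type A by Bavula and Jordan [BJ] and in type D by Levy [Le]. See also [Ca].
- For rational Cherednik algebras of $S_n$, Berest, Etingof and Ginzburg [BEG] solved both problems for transcendental parameters.
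- Tikaradze [T1, T2] solved the Morita problem for very generic Kleinian quantizations, for regular ones of type A, and for the full symplectic reflection algebras of products of finite subgroups of $SL_2$. He also treated certain rational parameters for $S_n$.

I know of no earlier result for general $X$. I also know of no classification covering all central characters of a simple Lie algebra of rank greater than one.

### Results

Let $U\subset X$ be the union of the symplectic leaves of codimension at most $2$. Along a leaf $\mathcal L$ of codimension $2$, the variety $U$ is étale locally the product of a Kleinian singularity and a smooth variety. Let $\Phi_{\mathcal L}$ be the corresponding ADE root system, and let $\widetilde U\to U$ be the minimal resolution. Put
$$\mathfrak P_X=H^2(\widetilde U,\mathbb C),\qquad \Lambda_X=c_1(\operatorname{Pic}\widetilde U).$$
The Namikawa Weyl group $W_X$ acts on $\mathfrak P_X$, and periods lie in $\mathfrak P_X/W_X$.

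Restricting $\lambda\in\mathfrak P_X$ to the fibre over a point of $\mathcal L$ gives a vector $\lambda_{\mathcal L}$ in the weight space $\mathfrak h^*_{\mathcal L}$ of $\Phi_{\mathcal L}$. Let $\Delta_X$ be the set of functionals $\lambda\mapsto\langle\lambda_{\mathcal L},\alpha\rangle$, for all $\mathcal L$ and all $\alpha\in\Phi_{\mathcal L}$. All these data are functorial for isomorphisms of varieties, graded or not.

Let $A$ and $A'$ be filtered quantizations of conical symplectic singularities $X$ and $X'$, with periods $\lambda$ and $\mu$.

**Theorem A.** *The algebras $A$ and $A'$ are isomorphic if and only if there is a Poisson isomorphism $\psi:X\to X'$, not necessarily graded, with $\psi^*\mu\in W_X\lambda$.*

**Theorem B.** *If $A$ and $A'$ are Morita equivalent, there are a Poisson isomorphism $\psi:X\to X'$ and $\chi\in\Lambda_X$ such that*

1. *$\psi^*\mu\in W_X(\lambda+\chi)$;*
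2. *for every $\alpha\in\Delta_X$ with $\alpha(\lambda)\in\mathbb Z$, the integers $\alpha(\lambda)$ and $\alpha(\lambda+\chi)$ have the same sign ($+$, $0$ or $-$).*

I do not claim a converse to Theorem B for general $X$. The converse does hold for Slodowy slices.

Let $e$ be a nilpotent element of a semisimple Lie algebra $\mathfrak g$, with Springer fibre $\mathcal B_e\subset\mathcal B$. Call $(\mathfrak g,e)$ *standard* if $H^2(\mathcal B,\mathbb C)\to H^2(\mathcal B_e,\mathbb C)$ is bijective. This holds for $e=0$. For simple $\mathfrak g$ it excludes exactly the orbits in Table 1 of [ACET], by [LNS]. Let $U(\mathfrak g,e)_\lambda$ be the central quotient of the finite $W$-algebra with Harish-Chandra parameter $\lambda\in\mathfrak h^*$. The algebras $U(\mathfrak g,0)_\lambda$ are the minimal primitive quotients of $U(\mathfrak g)$.

**Corollary C.** *Let $(\mathfrak g,e)$ and $(\mathfrak g',e')$ be standard.*

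1. *$U(\mathfrak g,e)_\lambda\cong U(\mathfrak g',e')_\mu$ if and only if some isomorphism $\mathfrak g\to\mathfrak g'$ sends $e$ to $e'$ and the central character $\lambda$ to $\mu$.*
2. *They are Morita equivalent if and only if some isomorphism $\mathfrak g\to\mathfrak g'$ sends $e$ to $e'$ and a central character $\nu$ to $\mu$, where $\nu-\lambda$ is an integral weight and $\langle\nu,\alpha^\vee\rangle$ has the sign of $\langle\lambda,\alpha^\vee\rangle$ for every coroot with $\langle\lambda,\alpha^\vee\rangle\in\mathbb Z$.*

Every nilpotent Slodowy slice other than a point is isomorphic to a standard one [Na4, Example 11]. So Corollary C covers the quantizations of all such slices, including all Kleinian singularities.

**Corollary D.** *Let $H_c$ be the rational Cherednik algebra of $S_n$, $n\ge2$, and $B_c$ its spherical subalgebra, normalized as in [BEG]. Let $c,c'\in\mathbb C$ be arbitrary.*

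1. *$B_c\cong B_{c'}$ if and only if $c'\in\{c,-1-c\}$.*
2. *If $H_c$ and $H_{c'}$, or $B_c$ and $B_{c'}$, are Morita equivalent, then $c'\in\pm c+\mathbb Z$. The converse holds if $c$ is not a rational number with denominator between $2$ and $n$.*

### Method and credit

We reduce modulo primes at which the periods lie in $\mathbb F_p$. There the centre of $A$ is the coordinate ring of $X$, and this produces $\psi$. The algebra extends to an Azumaya algebra on the smooth locus of a terminalization, and it splits over the completion of $X$. The first Chern class of the splitting bundle recovers the period modulo $p$. A lemma on rigid bundles shows that the choice of extension only contributes the Weyl group.

Passing to Poisson centres and back to characteristic zero is due to Belov-Kanel–Kontsevich [BKK] and Tsuchimoto [Ts]. Tikaradze [T2] used $\mathbb F_p$-valued parameters for Morita problems. The Azumaya algebras are modelled on [BMR, BK2, Ka2], and the torus construction of Section 3 on Kaledin's twistor deformations [Ka2]. Weight arguments for Brauer classes occur in [KT]. Section 6 uses the ideas of spherical twists [ST] and full sheaves [AV].

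## 2. Background

Let $\dim X=2n>0$, and drop the subscript $X$. We use the following results of Beauville, Kaledin, Namikawa, Bezrukavnikov–Kaledin and Losev. See [Ka1], [Na2]–[Na4], [BK1], [Lo1, §§2–3], [Lo2, §2] and [LMM, Ch. 4].

**(F1)** $X$ has finitely many leaves. It has a projective $\mathbb Q$-factorial terminalization $\pi:Y\to X$, to which every conical $\mathbb G_m$-action lifts. Both $X$ and $Y$ have rational Gorenstein singularities, and $H^{>0}(Y,\mathcal O)=0$. The smooth locus $Y^\circ$ is symplectic and its complement has codimension at least $4$. Hence $H^1(Y^\circ,\mathcal O)=H^2(Y^\circ,\mathcal O)=0$. Also $\pi^{-1}(U)=\widetilde U$, and its complement has codimension at least $2$.

**(F2)** $\operatorname{Pic}Y^\circ$ is finitely generated and $\operatorname{Pic}Y^\circ\otimes\mathbb C=H^2(Y^\circ,\mathbb C)=\mathfrak P$. Restriction gives
$$\mathfrak P=H^2(X^{\rm reg},\mathbb C)\oplus\bigoplus_{\mathcal L}(\mathfrak h_{\mathcal L}^*)^{\pi_1(\mathcal L)},\qquad W=\prod_{\mathcal L}W(\Phi_{\mathcal L})^{\pi_1(\mathcal L)}.$$
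Here $\pi_1(\mathcal L)$ acts by diagram automorphisms.

**(F3)** There is a universal graded Poisson deformation $\mathcal Y\to\mathfrak P$ of $Y$. It is analytically locally trivial, its base is identified with $\mathfrak P$ by the class of the relative symplectic form $\omega$, and $\mathfrak P^*$ has weight $d$. Line bundles on $Y$ extend to $\mathcal Y$. The affinization $\mathcal X$ of $\mathcal Y$ is conical and flat over $\mathfrak P$ with central fibre $X$. The map $\mathcal Y\to\mathcal X$ is projective, birational on each fibre, and an isomorphism over a dense open subset of $\mathfrak P$.

**(F4)** Filtered Poisson deformations and filtered quantizations of $X$ are both classified by $\mathfrak P/W$. Formal quantizations of $Y^\circ$ are classified by their periods. The one with period $\hbar\lambda$ is graded, and its $\mathbb G_m$-finite global sections modulo $\hbar-1$ form the filtered quantization with period $\lambda$. The orbit $W\lambda$ does not depend on the choice of $Y$ [Lo1, Remark 3.6].

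**Lemma 2.1.** *A nonzero homogeneous $j$-form $\beta$ on $X^{\rm reg}$, with $j\geq1$, has positive weight.*

*Proof.* Reflexive forms on klt varieties have functorial pull-backs [Ke]. Pull $\beta$ back along the action map $\mathbb A^1\times X\to X$. If $\beta$ has weight $w$, the restriction to $\{t\}\times X^{\rm reg}$ is $t^w\beta$ for $t\ne0$ and is zero for $t=0$. So $w>0$. ∎

**Lemma 2.2.** *Let $Y$ be any Cohen–Macaulay variety projective over an affine variety $X$. Let $\mathcal G$ be a vector bundle on an open set $Y^\circ$ whose complement has codimension at least $4$. Then $H^0(Y^\circ,\mathcal G)$ and $H^1(Y^\circ,\mathcal G)$ are finite $\mathbb C[X]$-modules. For a model over a sufficiently large finitely generated ring $R\subset\mathbb C$, they are $R$-free and commute with base change to fields.*

*Proof.* Extend $\mathcal G^\vee$ coherently to $Y$, resolve by vector bundles, and dualize. This gives a complex $E^0\to E^1\to E^2$ of bundles on $Y$ such that $0\to\mathcal G\to E^0\to E^1\to E^2$ is exact on $Y^\circ$. By depth, $H^i(Y^\circ,\mathcal G)=\mathbb H^i(Y,E^\bullet)$ for $i\le1$. The same holds for the model and its fibres. All hypercohomology groups on $Y$ are finite modules, so generic freeness applies. ∎

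**Lemma 2.3.** *There is a graded Poisson decomposition $X=X_0\times\mathbb C^{2l}$ in which $\{0\}\times\mathbb C^{2l}$ is the locus where the bracket has minimal rank.*

*Proof.* If the bracket is nonzero at the vertex, there are homogeneous $f,g$ with $\{f,g\}=1$. Their Hamiltonian derivations commute and have negative degree, so they are locally nilpotent. By Taylor's formula, $\mathbb C[X]$ is the tensor product of $\mathbb C[f,g]$ and their common kernel. Repeat until the bracket vanishes at the vertex of $X_0$. It vanishes nowhere else on $X_0$, because there are finitely many leaves and the action is contracting. ∎

## 3. Every $X$ is a torus reduction of a rigid singularity

Choose linearized line bundles $L_1,\dots,L_m$ on $\mathcal Y$ whose classes form a basis of $\mathfrak P$. They span a sublattice $\mathbb Z^m\subset\Lambda$ of finite index. Let $x_1,\dots,x_m$ be the dual coordinates on $\mathfrak P$. Put $L_\chi=\bigotimes L_j^{\chi_j}$ and
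$$S=\bigoplus_{\chi\in\mathbb Z^m}S_\chi,\qquad S_\chi=\Gamma(\mathcal Y,L_\chi),\qquad Z=\operatorname{Spec}S.$$
The torus $T=\mathbb G_m^m$ acts on $Z$, and $S^T=\mathbb C[\mathcal X]$.

**Proposition 3.1.** *After multiplying the grading of $X$ by a positive integer, $Z$ is a conical symplectic singularity. Its bracket is $T$-invariant, extends the bracket of $\mathbb C[\mathcal X]$, and satisfies $\{x_j,f\}=\chi_jf$ for $f\in S_\chi$. Its singular locus has codimension at least $4$, and $\mathfrak P_Z=0$.*

The sign in this formula fixes our sign convention for periods. Changing that convention affects none of the theorems.

*Proof.* **Step 1: cohomology of the family.** Let $\mathcal Y^\circ$ be the relative smooth locus and $\mathcal Y_l^\circ$ its part over $x_{l+1}=\dots=x_m=0$. Each graded cohomology group $M_l$ on $\mathcal Y^\circ_l$ used below has weights bounded below, by Lemma 2.2. Also $M_l/x_lM_l$ embeds in $M_{l-1}$. So we can use induction on $l$ and the graded Nakayama lemma.

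Let $L$ be a line bundle on $\mathcal Y^\circ$ that is trivial on $Y^\circ$, and linearize it. Induction gives $H^1(\mathcal Y_l^\circ,L^{\pm1})=0$. In particular $H^1(\mathcal Y^\circ,\mathcal O)=0$. Mutually inverse sections of $L^{\pm1}$ on $Y^\circ$ lift to homogeneous sections. Their product has weight $0$, so it equals $1$. Thus $\operatorname{Pic}\mathcal Y^\circ$ embeds in $\operatorname{Pic}Y^\circ$. By (F3) the map $\mathcal Y\to\mathcal X$ is small. So the $L_j$ span a subgroup of finite index in $\operatorname{Cl}\mathcal X=\operatorname{Pic}\mathcal Y^\circ$.

Next, $\mathbb H^2(Y^\circ,\Omega^{\ge1})=\mathfrak P$ by (F1). Induction shows that the $c_1(L_j)$ generate $\mathbb H^2(\mathcal Y^\circ,\Omega^{\ge1}_{\mathcal Y^\circ/\mathfrak P})$ over $\mathbb C[\mathfrak P]$. The class $[\omega]$ has weight $d$, so its coefficients are linear forms. By (F3),
$$[\omega]=\sum x_j\,c_1(L_j).\tag{1}$$

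**Step 2: singularities and grading.** The cone $\mathcal X$ has rational Gorenstein singularities, since it is a graded flat deformation of $X$. By [Br, Theorem 2], the Cox ring of a klt cone is finitely generated with Gorenstein canonical singularities. The ring $S$ is the ring of invariants of a finite group in the Cox ring of $\mathcal X$. So $S$ is finitely generated and has rational singularities.

The $T$-torsor $Z^s$ over $\mathcal Y$ defined by the $L_j$ is open in $Z$, because some $L_\chi$ is ample. Its complement has codimension at least $2$, because $\Gamma(Z^s,\mathcal O)=S$. Let $Z^\circ\subset Z^s$ be the preimage of $\mathcal Y^\circ$.

The $(\mathbb G_m\times T)$-invariants and the homogeneous units of $S$ are constants. So no nontrivial nonnegative combination of weights of nonconstant homogeneous generators is zero. Hence some cocharacter of $\mathbb G_m\times T$ gives a positive grading. We use this grading from now on. On $\mathbb C[\mathcal X]$ it is a positive multiple of the old one.

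**Step 3: the symplectic form.** Choose an affine cover of $\mathcal Y^\circ$ and generators $u_{ij}$ of $L_j$ on the $i$-th chart. View the $u_{ij}$ as functions on the torsor. In Čech terms, (1) gives relative $1$-forms $\eta_i$ with $d\eta_i=\omega$ such that the relative forms
$$\eta_i\pm\sum_jx_j\,d\log u_{ij}$$
agree on overlaps. Since $H^1(\mathcal Y^\circ,\mathcal O)=0$, we can lift the $\eta_i$ to absolute forms for which these expressions still agree. Let $\eta$ be the weight $d$ component of the resulting $T$-invariant form on $Z^\circ$.

The local formula shows that $d\eta$ is symplectic, has moment map $(x_j)$, and has reduced form $\omega$. Thus $Z$ is rational and Gorenstein with symplectic smooth locus. By [Na1, Theorem 6] it has symplectic singularities.

**Step 4: rigidity.** Suppose that $Z$ has a leaf $\mathcal L$ of codimension $2$. It misses $Z^s$, whose singular locus has codimension at least $4$. By (F3), $Z=Z^s$ over a dense open subset of $\mathfrak P$. So the moment map $\mathcal L\to\mathfrak P$ is not dominant. Its rank is the dimension of the $T$-orbits. Hence a one-dimensional subtorus $T_1$ fixes $\mathcal L$ pointwise.

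The Hamiltonian $x\in\mathfrak P^*$ of $T_1$ is constant on the cone $\overline{\mathcal L}$, so it vanishes there. The ideal $(x)\subset S$ is prime, as one checks on $Z^\circ$. Let $H$ be its zero set. Then $H/\!/T_1$ is irreducible, has dimension at most $\dim Z-2$, and contains $\overline{\mathcal L}$. So it equals $\overline{\mathcal L}$.

Every $S_\chi$ is nonzero, since $\mathcal Y$ is birational to its affinization. Choose $f_+,f_-\in S$ of positive and negative $T_1$-weight, neither divisible by $x$. A $T_1$-invariant product $f_+^af_-^b$ with $a,b>0$ vanishes on $\mathcal L$, hence on $H$. This contradicts the primality of $(x)$.

So the singular locus of $Z$ has codimension at least $4$. The group $\operatorname{Cl}Z=\operatorname{Pic}\mathcal Y^\circ/\langle L_j\rangle$ is finite. Thus $Z$ is its own $\mathbb Q$-factorial terminalization, and $\mathfrak P_Z=0$ by (F2). ∎

By (F4), $Z$ has a unique filtered quantization $\mathcal A$, and all its filtered Poisson deformations are trivial.

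Let $\zeta\in\mathbb G_m$ be a primitive $2d$-th root of unity. It reverses the bracket of $S$. By uniqueness, each element of $T\times\langle\zeta\rangle$ lifts to a filtered automorphism or anti-automorphism of $\mathcal A$. The lifts form an extension of $T\times\langle\zeta\rangle$ by a unipotent group. This extension splits by Mostow's theorem, as in [ACET, §2]. So $T$ acts on $\mathcal A$ and commutes with an anti-automorphism $\sigma$ lifting $\zeta$.

By Lemma 2.1 and the Euler homotopy, homogeneous Poisson derivations of $S$ are Hamiltonian. By descending induction on degree, filtered derivations of $\mathcal A$ are inner. We obtain $h_j\in\mathcal A^T_{\le d}$ with symbol $x_j$ such that
$$[h_j,b]=\chi_jb\quad\text{for }b\text{ of weight }\chi.$$
The element $\sigma(h_j)+h_j$ is central, hence constant. Normalize $h_j$ so that $\sigma(h_j)=-h_j$.

**Lemma 3.2.** *The algebra $A_\lambda=\mathcal A^T/(h_j-\lambda_j)_j$ is the filtered quantization of $X$ with period $\lambda$.*

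*Proof.* This is the quantum Duistermaat–Heckman formula; compare [Lo3, §5.4]. The $x_j$ form a regular sequence, so $\operatorname{gr}A_\lambda=\mathbb C[X]$. Microlocalize $\mathcal A$ on $Z^\circ$ and take $T$-invariants. This gives a graded quantization of $\mathcal Y^\circ/\mathfrak P$ whose specialization at $\lambda$ has sections $A_\lambda$.

By gradedness its relative period is $[\omega]+\hbar c$ with $c\in\mathfrak P$ [Lo3, §2.3]. So the specialization has period $\lambda+c$. Passing to the opposite quantization negates the period, and $\sigma$ identifies the opposite with the specialization at $-\lambda$. Hence $c=0$. ∎

We make all these choices for the factor $X_0$ of Lemma 2.3, and then take products with $\mathbb C^{2l}$ and with its Weyl algebra.

## 4. The centre in characteristic $p$

### Conventions

Choose a finitely generated ring $R\subset\mathbb C$, smooth over $\mathbb Z$, over which the preceding data have flat models. We require that $\zeta,\lambda_j\in R$ and $\operatorname{gr}\mathcal A_R=S_R$. In Section 7 we also include the data for $A'$ and a given Morita equivalence.

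For every nonzero $f\in R$, the ring $R[1/f]$ maps to a number field, and hence to some $\mathbb F_p$. Choose homomorphisms $R\to\mathbb F_{p_i}$ such that each nonzero element of $R$ is killed by only finitely many of them. They lift to $\mathbb Z/p_i^2$ by smoothness.

Fix a nonprincipal ultrafilter on the indices $i$. We write $p=p_i$ and $k=\overline{\mathbb F}_p$. **All statements in characteristic $p$ are asserted for a set of indices in the ultrafilter.**

The ultraproduct of the fields $k$ contains $R$, is algebraically closed, and has the cardinality of $\mathbb C$. Identify it with $\mathbb C$ over $R$. Every finite-type object over $\mathbb C$ now has reductions over the fields $k$. Conversely, a sequence of polynomial maps of bounded degree defines a map over $\mathbb C$.

We use the same letters for objects and their reductions. Normality, the Cohen–Macaulay property, the codimension bounds and the structure of $\widetilde U\to U$ persist. So do the cohomology vanishings in (F1). By Lemma 2.2, the conclusion of Lemma 2.1 persists for forms on $Y^\circ$ and on $Z^{\rm reg}$. Also $H^1(Z^{\rm reg},\mathcal O)=0$ by depth. Hence locally exact $1$-forms on $Y^\circ$ or $Z^{\rm reg}$ are exact.

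Let $F$ denote the $k$-linear Frobenius endomorphism of a variety defined over $\mathbb F_p$. Let $\mathsf C$ be the Cartier operator. Its kernel on closed $1$-forms consists of the locally exact forms. For a vector field $\xi$ it satisfies
$$(\mathsf C\alpha)(\xi)^p=\alpha(\xi^p)-\xi^{p-1}(\alpha(\xi)).$$

Lifting to $\mathbb Z/p^2$ gives the centre of $\mathcal A_{\mathbb F_p}$ the Poisson bracket $\{z,z'\}=-[\tilde z,\tilde z']/p$. We extend it $k$-linearly, and treat $A_\lambda$ in the same way.

**Lemma 4.1.** *Over $\mathbb F_p$ we have $\operatorname{gr}\operatorname{Cent}(\mathcal A)=S^p$. The bracket on the centre lowers degree by at least $pd$, and its leading term is $\{f^p,g^p\}=\{f,g\}^p$.*

*Proof.* Write $|g|$ for the degree of $g$, and $H_g=\{g,\cdot\}$. Say that a derivation $\delta$ of $\mathcal A$ has *level* $w$ if it raises degree by at most $w-d$. Its symbol is then $g\mapsto\alpha_\delta(H_g)$, for a closed $1$-form $\alpha_\delta$ of weight $w$ on $Z^{\rm reg}$. If $c\in\mathcal A_{\le w}$ has symbol $\bar c$, then $\alpha_{\operatorname{ad}c}=-d\bar c$.

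Let $b\in\mathcal A_{\le|g|}$ lift a homogeneous element $g$. Consider elements
$$z=b^p-b',\qquad b'\in\mathcal A_{\le p(|g|-d)+d}.\tag{2}$$
Since $\operatorname{ad}(b^p)=(\operatorname{ad}b)^p$, the derivation $\operatorname{ad}z$ has level $p(|g|-d)+d$. Call $z$ *good* if $\operatorname{ad}z$ has smaller level. In that case the symbol $g'$ of $b'$ satisfies $H_{g'}=H_g^p$.

Let $z$ be good and let $\delta$ have level $w$. In characteristic $p$ we have $\delta(b^p)=(\operatorname{ad}b)^{p-1}\delta(b)$. Therefore $\delta(z)$ lies in $\mathcal A_{\le w+p(|g|-d)}$, with symbol
$$H_g^{p-1}(\alpha_\delta(H_g))-\alpha_\delta(H_g^p)=-(\mathsf C\alpha_\delta)(H_g)^p.\tag{3}$$

Let $g_i$ be homogeneous generators of $S$. We show by descending induction on $j\le d$ that there are elements $z_i$ of the form (2) for which $\operatorname{ad}z_i$ has level $p(|g_i|-d)+j$. The case $j=d$ is clear. Given such $z_i$, let $\alpha_i$ be the associated forms. It suffices to prove that they are exact. Indeed, if $\alpha_i=dc_i$, adding a lift of $c_i$ to $z_i$ lowers the level.

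If $p\nmid j$, the weight of $\alpha_i$ is prime to $p$, and the Euler homotopy shows that $\alpha_i$ is exact.

If $p\mid j$, then $j\le0$ because $p>d$. So the $z_i$ are good. Apply (3) to $[z_i,z_l]=-[z_l,z_i]$. We get
$$(\mathsf C\alpha_i)(H_{g_l})=-(\mathsf C\alpha_l)(H_{g_i}).$$
The fields $H_{g_i}$ generate the tangent bundle of $Z^{\rm reg}$. This identity therefore defines a $2$-form $\beta$ with $\beta(H_{g_i},\cdot)=\mathsf C\alpha_i$. The form $\mathsf C\alpha_i$ has weight $|g_i|-d+j/p$, so $\beta$ has weight $j/p\le0$. Hence $\beta=0$. So each $\alpha_i$ is locally exact, and thus exact.

For $j$ sufficiently negative, $\operatorname{ad}z_i$ kills the generators of $\mathcal A$. Then $z_i$ is central, with symbol $g_i^p$. Conversely, symbols of central elements are Poisson central, and the Poisson centre of the normal ring $S$ is $S^p$. This proves the first claim.

Now lift $z_i$ to $\tilde z_i=\tilde b_i^{\,p}-\tilde b_i'$ over $\mathbb Z/p^2$, keeping the degree bounds. The derivation $\delta=[\tilde z_i,\cdot]/p$ of $\mathcal A_{\mathbb F_p}$ has level $p|g_i|$ and symbol $g_i^{p-1}H_{g_i}$. So $\alpha_\delta=-g_i^{p-1}dg_i$ and $\mathsf C\alpha_\delta=-dg_i$. By (3), $\delta(z_l)$ has degree at most $p(|g_i|+|g_l|-d)$ and symbol $-\{g_i,g_l\}^p$. The Leibniz rule finishes the proof. ∎

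**Proposition 4.2.** *There is a Poisson isomorphism $s:S_k\to\operatorname{Cent}(\mathcal A_k)$ with $\operatorname{gr}s=F^*$. It multiplies $T$-weights by $p$, intertwines $\zeta$ with $\sigma$, and satisfies*
$$s(x_j)=h_j^p-h_j.$$
*It induces a Poisson isomorphism $k[X]\to\operatorname{Cent}(A_{\lambda,k})$ that multiplies degrees by $p$.*

*Proof.* For each $j$, take the ultraproduct of the spaces $\operatorname{Cent}(\mathcal A_k)_{\le pj}$. By Lemma 4.1, their union is a filtered Poisson deformation of the complex algebra $S$. After dividing $T$-weights by $p$, it carries an action of $T\times\langle\zeta\rangle$ lifting the action on $S$.

This deformation is trivial because $\mathfrak P_Z=0$. Two splittings of an extension of a reductive group by a unipotent group are conjugate, so it has an equivariant trivialization. The trivialization is specified by the images of finitely many generators, subject to finitely many identities. Its reduction is $s$.

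The element $y_j=h_j^p-h_j$ is central. For a central element $z$ of weight $p\chi$, a lift of the same weight satisfies $h_j\tilde z=\tilde z(h_j+p\chi_j)$. It follows that $\{y_j,z\}=\chi_jz$. So $s^{-1}(y_j)-x_j$ is Poisson central of degree less than $d<p$, and is therefore constant. It changes sign under $\zeta$, so it is zero.

The reduction of $\lambda_j$ lies in $\mathbb F_p$, so $s(x_j)$ vanishes in $A_{\lambda,k}$. Thus $s$ induces a Poisson map $k[X]\to\operatorname{Cent}(A_{\lambda,k})$. Its associated graded map is $F^*$, which is an isomorphism onto the Poisson centre of $k[X]$. So the map is bijective. ∎

On the factor $\mathbb C^{2l}$ we take $s$ to send each Darboux coordinate $u$ to $u^p$.

## 5. Splitting bundles and the period

In this section we work over $k$. Put $r=p^n$, and choose $a\in\mathbb Z^m$ congruent modulo $p$ to the reduction of $\lambda$.

### Azumaya algebras

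Through $s$, the Rees algebra of $\mathcal A_k$ is a finite module over $S[t]$, where $\deg t=1$. Localize it over $Z^s$ and take the component of $T$-weight $\chi$. We obtain a coherent $\mathbb G_m$-equivariant sheaf $\mathcal E_\chi$ on $\mathcal Y\times\mathbb A^1$. It has no $t$-torsion, and $\mathcal E_\chi/t=F_*L_\chi$. Regard $h_j$ as an element of Rees degree $d$, and set
$$\mathcal D_a=\mathcal E_0\Big/\sum_j\mathcal E_0(h_j-a_jt^d),\qquad \mathcal N_a=\mathcal E_a\Big/\sum_j\mathcal E_ah_j.$$
Then $\mathcal D_a$ is an algebra and $\mathcal N_a$ is a $\mathcal D_a$–$\mathcal D_0$-bimodule. By Proposition 4.2 the $x_j$ act by zero, so these are sheaves on $Y\times\mathbb A^1$. Let $D_a$ and $N_a$ be their restrictions to $t=1$.

**Lemma 5.1.**

1. *$\mathcal D_a$ and $\mathcal N_a$ are locally free of rank $r^2$ on $Y^\circ\times\mathbb A^1$. At $t=0$ they are $F_*\mathcal O_Y$ and $F_*(L_a|_Y)$.*
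2. *$\Gamma(Y,D_a)=A_{\lambda,k}$ and $H^{>0}(Y,D_a)=0$.*
3. *On $Y^\circ$, the algebras $D_a$ and $D_0$ are Azumaya, and $N_a$ is a Morita bimodule.*

*Proof.* Every nonempty closed $\mathbb G_m$-stable subset of $Y\times\mathbb A^1$ meets $t=0$, because $Y$ is proper over the cone $X$.

(1) The sheaf $L_\chi$ is Cohen–Macaulay and the $x_j$ form a regular sequence on it. Along $Y\times\{0\}$ we may therefore permute the regular sequence formed by $t$ and the $h_j-a_jt^d$, or by $t$ and the $h_j$. So both sheaves are maximal Cohen–Macaulay along $t=0$, and hence everywhere. They are thus locally free on the smooth locus. Their fibres at $t=0$ are as stated by construction.

(2) The groups $H^i(Y\times\mathbb A^1,\mathcal D_a)$ are finite graded modules. Since $H^{>0}(Y,\mathcal O)=0$, Nakayama's lemma shows that they vanish for $i>0$. It also shows that $H^0$ is the Rees algebra of $A_{\lambda,k}$. Now set $t=1$.

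(3) The non-Azumaya locus of $\mathcal D_a$ in $Y^\circ\times\mathbb G_m$ is the zero set of the determinant of $\mathcal D_a\otimes\mathcal D_a^{\rm op}\to\mathcal End(\mathcal D_a)$. Suppose it is nonempty. Its closure meets $t=0$ in dimension at least $2n-1$, so it contains a point $(y,0)$ with $y\in Y^\circ$.

Pull back along a formal curve $\operatorname{Spec}k[[u]]$ through this point whose generic point lies in the locus. We get a free $k[[u]]$-algebra $B$ with a bracket $[\ ,\ ]/t^d$. Its special fibre is the ring of a Frobenius neighbourhood of a point in a symplectic variety. This is a truncated polynomial ring whose Hamiltonian fields generate all derivations. It therefore has no nonzero proper Poisson ideal.

A nonzero proper ideal of $B[1/u]$ would give such an ideal, by intersecting with $B$ and reducing. So $B[1/u]$ is simple. The same argument applies after any finite extension of $k((u))$. Hence $B[1/u]$ is central simple, a contradiction.

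The same proof applies to $D_0$. Finally, a locally free bimodule of rank $r^2$ between Azumaya algebras of degree $r$ is invertible. ∎

### Splitting over the completion

Let $\widehat X$ be the spectrum of the completed local ring at the vertex. A hat denotes base change to $\widehat X$.

**Proposition 5.2.** *The groups $\operatorname{Br}\widehat Y^\circ$ and $\operatorname{Pic}\widehat Y^\circ$ have no $p$-torsion. The $L_j$ form a basis of $\operatorname{Pic}(\widehat Y^\circ)/p$.*

*Proof.* On the regular scheme $\widehat Y^\circ$ we have the exact sequence of étale sheaves (see [Sh, §2])
$$0\to\mathcal O^\times/p\xrightarrow{d\log}\Omega^1_{\rm cl}\xrightarrow{\iota-\mathsf C}\Omega^1\to0,$$
where $\iota$ is the inclusion.

On $Y^\circ$, the vanishing of $H^1(\mathcal O)$ and $H^2(\mathcal O)$ gives $H^1(d\mathcal O)=0$. Hence $\mathsf C:H^i(Y^\circ,\Omega^1_{\rm cl})\to H^i(Y^\circ,\Omega^1)$ is surjective for $i=0$ and injective for $i=1$. It divides weights by $p$ and kills weights prime to $p$. By Lemma 2.2 these four groups are finite over $k[X]^p$. By flat base change, the corresponding groups on $\widehat Y^\circ$ are the products of their weight spaces.

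*Degree $0$.* All weights are positive. Choose a section $\mathsf C^{-1}$ of $\mathsf C$ in each weight. Then
$$\eta=(\iota-\mathsf C)\Big(-\sum_{j\ge1}\mathsf C^{-j}\eta\Big),$$
and the series converges. So $\iota-\mathsf C$ is surjective on $H^0$.

Suppose $\beta$ is closed and $\mathsf C\beta=\beta$. Its lowest term is killed by $\mathsf C$, so it equals $df$ for some $f$ of positive degree. Subtract $d\log(1+f)$ and repeat. In the limit, $\beta$ is $d\log$ of a global unit. By the sequence $0\to\mathcal O^\times\xrightarrow{p}\mathcal O^\times\to\mathcal O^\times/p\to0$, the Picard group has no $p$-torsion.

*Degree $1$.* By the surjectivity just proved, $H^1(\mathcal O^\times/p)$ consists of the classes $v=(v_w)\in H^1(\Omega^1_{\rm cl})$ with $\iota v=\mathsf Cv$. Injectivity of $\mathsf C$ gives $v_w=0$ when $p\nmid w$. The equations $\mathsf Cv_{pw}=\iota v_w$ then give $v_w=0$ for all $w\ne0$. So $\iota v$ lies in
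$$K=\ker\big(d:H^1(Y^\circ,\Omega^1)_0\to H^1(Y^\circ,\Omega^2)_0\big).$$

In characteristic zero, (F1), Lemma 2.1 and the Hodge–de Rham spectral sequence in weight $0$ give $K=H^2(Y^\circ,\mathbb C)$. So $K$ has basis $c_1(L_j)$. By Lemma 2.2 this remains true over $k$.

Solutions $v_i$ that are independent over $\mathbb F_p$ have $k$-independent images in $K$. Indeed, take a shortest relation $\sum c_i\iota v_i=0$ with $c_1=1$. Then $\mathsf C(\sum c_i^pv_i)=0$, so $\sum c_i^pv_i=0$. Apply $\iota$ and subtract. Minimality forces all $c_i\in\mathbb F_p$, so $\sum c_iv_i=0$, a contradiction.

Thus $H^1(\mathcal O^\times/p)$ has dimension at most $m$ over $\mathbb F_p$, and the $L_j$ form a basis. Now use the exact sequence
$$0\to\operatorname{Pic}/p\to H^1(\mathcal O^\times/p)\to H^2(\mathcal O^\times)[p]\to0.\qquad∎$$

The $p$-adic completion of $\operatorname{Pic}\widehat Y^\circ$ is therefore $\Lambda_p=\Lambda\otimes\mathbb Z_p$. For a coherent sheaf $\mathcal G$ on $\widehat Y^\circ$ or $Y^\circ$, let $c(\mathcal G)\in\Lambda_p$ be the class of its determinant. On reductions of complex line bundles, $c$ is the usual class in $\Lambda$.

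The Brauer class of $D_0$ is killed by $r$, so $D_0=\mathcal End(V_0)$ on $\widehat Y^\circ$ for some bundle $V_0$. Since $\operatorname{Pic}(Y^\circ\times\mathbb A^1)=\operatorname{Pic}Y^\circ$, we get $c(F_*\mathcal O)=c(D_0)=0$.

If $L$ is defined over $\mathbb F_p$, its norm along $F$ satisfies $\operatorname{Nm}(L)^p=\operatorname{Nm}(F^*L)=L^{p^{2n}}$. Also
$$\det F_*\mathcal G=\operatorname{Nm}(\det\mathcal G)\otimes(\det F_*\mathcal O)^{\operatorname{rk}\mathcal G}.$$
So for any coherent sheaf $\mathcal G$ on $Y^\circ$ whose determinant is defined over $\mathbb F_p$,
$$c(F_*\mathcal G)=p^{2n-1}c(\mathcal G).\tag{4}$$

**Proposition 5.3.** *On $\widehat Y^\circ$ we have $D_a=\mathcal End(V)$ for a bundle $V$ of rank $r$. Every such $V$ satisfies*
$$c(V)/r\in a/p+\Lambda_p.$$

*Proof.* The anti-automorphism $\sigma$ gives $\zeta^*D_0\cong D_0^{\rm op}$. So $\zeta^*V_0\cong V_0^\vee\otimes L$ for a line bundle $L$. Since $\zeta$ fixes the $L_j$, it acts trivially on $\Lambda_p$. Thus $2c(V_0)\in r\Lambda_p$. As $p$ is odd, $c(V_0)\in r\Lambda_p$.

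Put $V=N_a\otimes_{D_0}V_0$. Then $D_a=\mathcal End(V)$ and $N_a=V\otimes V_0^\vee$. Lemma 5.1(1) and (4) give
$$r\,(c(V)-c(V_0))=c(N_a)=c(F_*L_a)=p^{2n-1}a.$$
Any other splitting bundle differs from $V$ by a line bundle. ∎

## 6. Rigid bundles on a Kleinian resolution

Let $\Sigma$ be the minimal resolution of an excellent local rational double point. Assume that its exceptional curves $C$ are projective lines over the residue field. Let $\Sigma^\circ$ be their complement.

Let $\Phi$ be the associated root system, with simple roots $\alpha_C$ and $\langle\alpha_C,\alpha_{C'}\rangle=-C\cdot C'$. Let $W_{\rm aff}=W(\Phi)\ltimes\mathbb Z\Phi$. Define the *slope* $v(V)\in\mathbb Q\Phi$ of a vector bundle by
$$\langle v(V),\alpha_C\rangle=\deg(V|_C)/\operatorname{rk}V.$$
Call $V$ *rigid* if $\operatorname{Ext}^1(V,V)=0$.

**Lemma 6.1.** *Let $V_1,V_2$ be nonzero rigid bundles on $\Sigma$.*

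1. *If they are isomorphic on $\Sigma^\circ$, their slopes are $W_{\rm aff}$-conjugate.*
2. *If each is a summand of a direct sum of copies of the other, then $\langle v(V_1),\alpha\rangle-j$ and $\langle v(V_2),\alpha\rangle-j$ have the same sign for all $\alpha\in\Phi$ and $j\in\mathbb Z$.*

*Proof.* **A reflection operation.** Coherent sheaves on $\Sigma$ have no $H^2$. So if $V$ is rigid, then $H^1(\mathcal End(V|_C))=0$. Hence
$$V|_C=\mathcal O(b)^{q}\oplus\mathcal O(b+1)^{q'}\quad\text{with }q>0.$$
Let $Q=\mathcal O_C(b)^q$, and let $V'=\tau_CV$ be the kernel of $V\to Q$. It is a vector bundle of slope $v(V)+(q/\operatorname{rk}V)\alpha_C$. This is the reflection of $v(V)$ in the hyperplane $\langle\cdot,\alpha_C\rangle=b+1$.

We check that $V'$ is rigid. We have $\operatorname{Hom}(Q,Q)=\operatorname{Hom}(V,Q)$ and $\operatorname{Ext}^1(Q,Q)=0$. So $\operatorname{Hom}(V',Q)=0$, and
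$$\operatorname{Ext}^1(V',V')=\ker\big(\operatorname{Ext}^1(V',V)\to\operatorname{Ext}^1(V',Q)\big).$$
Since $\operatorname{Ext}^{>0}(V,V)=\operatorname{Ext}^{>0}(V,Q)=0$, this map is identified with $\operatorname{Ext}^2(Q,V)\to\operatorname{Ext}^2(Q,Q)$. That is the map
$$H^1(C,V|_C(-b-2))^q\to H^1(C,Q(-b-2))^q,$$
which is bijective.

**Proof of (1).** Let $V$ be rigid and put $M=\Gamma(\Sigma^\circ,V)$, a finite module. After twisting $V$ by a large multiple of the exceptional divisor, we have $\Gamma(\Sigma,V)=M$. This changes the slope by an element of $\mathbb Z\Phi$.

While $b<0$ for some curve $C$, replace $V$ by $\tau_CV$. No section is lost, because $\Gamma(Q)=0$. Let $G\subset V$ be the subsheaf generated by $M$. The quotient $V/G$ is supported on the exceptional curves, and each step lowers its total length at their generic points. So the process stops, and then every $V|_C$ is globally generated.

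We claim that now $V=G$. This proves (1), because $G$ depends only on $V|_{\Sigma^\circ}$. It suffices to show that $H^1(V(-C_1))=0$ for each exceptional curve $C_1$. Indeed, sections of $V|_{C_1}$ then lift to $V$, so $V$ is globally generated.

Choose a chain of positive roots from $\alpha_{C_1}$ to the highest root, adding one simple root at each step. It gives divisors $C_1=\Theta_1<\dots<\Theta_h$ with $\Theta_{j+1}=\Theta_j+C_{j+1}$ and $\Theta_j\cdot C_{j+1}=1$. The divisor $\Theta_h$ has full support and $\Theta_h\cdot C\le0$ for all $C$.

Continue periodically by $\Theta_{j+h}=\Theta_j+\Theta_h$. Then $\Theta_j\cdot C_{j+1}\le1$ for all $j$. Each quotient $V(-\Theta_j)/V(-\Theta_{j+1})$ is thus a sum of line bundles of degree at least $-1$ on $\mathbb P^1$, and has no $H^1$. The theorem on formal functions gives $H^1(V(-C_1))=0$.

**Proof of (2).** The same degrees occur in $V_1|_C$ and $V_2|_C$. So the two numbers $\langle v(V_i),\alpha_C\rangle$ either both equal $b$ or both lie in $(b,b+1)$. This proves (2) for simple roots.

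On both bundles, $\tau_C$ is the same additive functor
$$V\mapsto\ker\big(V\to\operatorname{Hom}(V,\mathcal O_C(b))^*\otimes\mathcal O_C(b)\big).$$
It therefore preserves the hypothesis. It also moves both slopes by the same affine reflection, whose linear part is the simple reflection in $\alpha_C$. A sequence of these operations reduces any root to a simple root. ∎

## 7. Proofs of Theorems A and B

### Theorem B and necessity in Theorem A

Write $A=A_\lambda$. A Morita equivalence gives
$$A'\cong\varepsilon\operatorname{Mat}_q(A)\,\varepsilon\tag{5}$$
for a full idempotent $\varepsilon$. For an isomorphism, take $q=1$ and $\varepsilon=1$.

Choose a good filtration of the right module $M=\varepsilon A^q$. Choose a filtered free complex $P_2\to P_1\to P_0$ lifting the start of a free resolution of $\operatorname{gr}M$. Take $R$ large enough that these data, the equivalence and its inverse are defined over $R$. Primes denote the objects attached to $A'$.

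**Step 1: the isomorphism $\psi$.** By (5), the map $z\mapsto z\varepsilon$ identifies the centres of $A_k$ and $A'_k$. It is Poisson. Indeed, for lifts of central elements $z,w$, both $\varepsilon\tilde z(1-\varepsilon)$ and $(1-\varepsilon)\tilde w\varepsilon$ are divisible by $p$. So $\varepsilon\tilde z\varepsilon\tilde w\varepsilon=\varepsilon\tilde z\tilde w\varepsilon$ modulo $p^2$.

The map $A'\to\operatorname{Mat}_q(A)$ increases degrees at most linearly. Since $\varepsilon$ is full, $z$ is recovered from the entries of $z\varepsilon$ by a fixed two-sided linear combination. So $\deg_A z$ is bounded by a linear function of $\deg_{A'}(z\varepsilon)$, independently of $p$. The inverse equivalence gives the reverse bound.

By Proposition 4.2 we obtain Poisson isomorphisms $X_k\to X'_k$ which, together with their inverses, have bounded degree. They are the reductions of a Poisson isomorphism $\psi:X\to X'$.

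By Lemma 2.3, $\psi(0)$ lies in the factor $\{0\}\times\mathbb C^{2l}$ of $X'$. An automorphism $u\mapsto u+v$ of the Weyl factor of $A'_k$, with $v$ a scalar, acts on the centre by $u^p\mapsto u^p+v^p$. Compose the reduction of (5) with such an automorphism. This changes $\psi$ by a translation, so we may assume $\psi(0)=0$.

From now on we identify $X$ with $X'$ by $\psi$. This identifies their completions, their resolutions $\widetilde U$ and their lattices $\Lambda$.

**Step 2: three bundles.** Let $V$ and $V'$ be splitting bundles of $D_a$ and $D'_{a'}$, as in Proposition 5.3. Put $V''=\varepsilon V^{\oplus q}$. All three are bundles on $\widetilde U\times_X\widehat X$. This scheme has the same Picard group as $\widehat Y^\circ$ and $\widehat Y'^\circ$.

We claim that there is $\chi\in\Lambda$, independent of $p$, with
$$c(M\otimes_AD_a)=p^{2n-1}\chi.\tag{6}$$

Tensor the Rees complex of $P_\bullet$ with $\mathcal D_a$, and let $\mathcal M$ be its zeroth homology. At $t=1$ it is $M\otimes_AD_a$, so it is locally free on $Y^\circ\times\mathbb G_m$. At $t=0$ we have $\mathcal M/t=F_*\pi^*\operatorname{gr}M$.

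By the universal coefficient sequence, the kernel of $t$ on $\mathcal M$ is $F_*\mathcal T$ for a quotient $\mathcal T$ of $\mathbf L_1\pi^*\operatorname{gr}M$. The latter sheaf comes from characteristic zero and is supported on the exceptional locus. So the divisorial cycle of $\mathcal T$ is $\sum n_EE$, where $E$ runs over the exceptional divisors and the $n_E\ge0$ are bounded independently of $p$. The $n_E$ are thus constant on a set in the ultrafilter. Put
$$\chi=c_1(\pi^*\operatorname{gr}M)-\sum n_E[E].$$
The line bundle $\det\mathcal M$ has isomorphic restrictions to $t=0$ and $t=1$. Together with (4), this gives (6). If $M=A$ with its given filtration, then $\chi=0$.

Over $\widehat X^{\rm reg}$, the isomorphism (5) and Lemma 5.1(2) give $\mathcal End(V'')\cong\mathcal End(V')$. So $V''$ has rank $r$. After twisting $V'$ by a line bundle we have
$$V'\cong V''\quad\text{on }\widehat X^{\rm reg}.\tag{7}$$
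Since $M\otimes_AD_a=V''\otimes V^\vee$, Proposition 5.3 and (6) give
$$\frac{c(V)}r\in\frac ap+\Lambda_p,\qquad \frac{c(V'')}r=\frac{c(V)}r+\frac\chi p,\qquad \frac{c(V')}r\in\frac{a'}p+\Lambda_p.\tag{8}$$

**Step 3: the component in $H^2(X^{\rm reg})$.** Each exceptional divisor $E$ stays irreducible over $\widehat X$. Indeed, the functions on its normalization form a graded domain finite over $k[X]$, and the completion of this domain is local. So the base change of the normalization is connected and normal.

By (7), $c(V')-c(V'')$ is therefore a combination of the classes $[E]$. Let $\overline\Lambda$ be the image of $\Lambda$ in $H^2(X^{\rm reg},\mathbb C)$. It is a lattice in which the $[E]$ vanish. By (8), $a'\equiv a+\chi$ in $\overline\Lambda/p$. Passing to the ultraproduct, $\mu$ and $\lambda+\chi$ have the same image in $H^2(X^{\rm reg},\mathbb C)$.

**Step 4: the components at the leaves.** Let $\mathcal L$ be a leaf of codimension $2$. Base change $Y$ to the strict henselization of $\widehat X$ at a generic point of the preimage of $\mathcal L$. We obtain a surface $\Sigma$ as in Section 6, with root system $\Phi_{\mathcal L}$.

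By Lemma 5.1(2) and flat base change, $V$ and $V'$ are rigid on $\Sigma$. So is the summand $V''$ of $V^{\oplus q}$. By (8), modulo the weight lattice of $\Phi_{\mathcal L}$,
$$v(V)\equiv a_{\mathcal L}/p,\qquad v(V')\equiv a'_{\mathcal L}/p.$$
Moreover $v(V'')=v(V)+\chi_{\mathcal L}/p$ exactly.

By (7) and Lemma 6.1(1), $a'_{\mathcal L}\equiv w(a+\chi)_{\mathcal L}$ modulo $p$ for some $w\in W(\Phi_{\mathcal L})$. This group is finite, so $w$ is constant on a set in the ultrafilter. Hence
$$\mu_{\mathcal L}=w(\lambda+\chi)_{\mathcal L}.$$

Both $\mu_{\mathcal L}$ and $(\lambda+\chi)_{\mathcal L}$ are $\pi_1(\mathcal L)$-invariant. It follows that they are conjugate under $W(\Phi_{\mathcal L})^{\pi_1(\mathcal L)}$. To see this, order $\mathbb C$ lexicographically. The invariant subgroup moves each invariant vector to a dominant one, and each $W(\Phi_{\mathcal L})$-orbit contains exactly one dominant vector.

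With Step 3 and (F2), this gives $\mu\in W(\lambda+\chi)$. This proves Theorem B(1). Since $\chi=0$ for an isomorphism, it also proves necessity in Theorem A.

**Step 5: signs.** Let $\alpha\in\Phi_{\mathcal L}$ and suppose that $l=\langle\lambda_{\mathcal L},\alpha\rangle$ is an integer. Then $\langle a_{\mathcal L},\alpha\rangle\equiv l$ modulo $p$. So for some integer $j$,
$$\langle v(V),\alpha\rangle=j+\frac lp,\qquad\langle v(V''),\alpha\rangle=j+\frac{l+\langle\chi_{\mathcal L},\alpha\rangle}p.$$
Since $\varepsilon$ is full, $V$ is a summand of a sum of copies of $V''$. Lemma 6.1(2) now gives Theorem B(2). ∎

### Sufficiency in Theorem A

Identify $X$ with $X'$ by $\psi$. We may assume that $\mu=\lambda$. After a translation, which acts trivially on $\mathfrak P$, we may assume that the two vertices agree. Both $\mathbb G_m$-actions lift to $Y$.

By (F4), the formal quantizations of $Y^\circ$ attached to $A$ and $A'$ are isomorphic over $\mathbb C[[\hbar]]$. Take global sections and complete at the maximal ideal $\mathfrak m$ of the vertex. We obtain one complete local algebra $B$ with two $\mathbb G_m$-actions. Both rescale $\hbar$ and have finite-dimensional weight spaces. Their algebras of finite vectors, modulo $\hbar-1$, are $A$ and $A'$.

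Let $G_l$ be the algebraic group of automorphisms of $B/\mathfrak m^l$ that preserve $\mathbb C\hbar$. Consider the elements of $G_l$ that conjugate the second action to one commuting with the first. They form a closed subvariety, which is nonempty because maximal tori are conjugate. A countable inverse limit of nonempty complex varieties is nonempty. So there is such an automorphism $g$ of $B$.

When the two actions commute, each weight space of one is a finite-dimensional representation of the other. They therefore have the same finite vectors. Thus $g$ identifies the two algebras of finite vectors and sends $\hbar$ to a nonzero multiple of $\hbar$. Rescaling by $\mathbb G_m$ and setting $\hbar=1$ gives $A\cong A'$. ∎

## 8. Proofs of the corollaries

*Proof of Corollary C.* Let $X$ be the nilpotent Slodowy slice at $e$ and $Y$ its Springer resolution. For a standard pair, $\mathfrak P_X=\mathfrak h^*$ and $W_X$ is the Weyl group of $\mathfrak g$ ([LNS], [Na4, Example 11]). The algebra $U(\mathfrak g,e)_\lambda$ has period $\lambda$ [Lo3, §5].

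The fibres over the codimension $2$ leaves are subregular Springer fibres. The classes of their components are exactly the simple coroots. Hence $\Lambda_X$ is the weight lattice. The $W_X$-stable set $\Delta_X$ contains all coroots.

Let $\psi:X\to X'$ be an isomorphism. Then $\psi^*$ matches the simple coroots and the Weyl groups. It therefore matches the simple reflections and the simple roots, so it comes from an isomorphism $\mathfrak g\to\mathfrak g'$. Identify the two Lie algebras by this isomorphism, so that $\psi^*$ is the identity.

The induced map $Y\dashrightarrow Y'$ is an isomorphism in codimension one. It matches the classes of strictly dominant weights, which are ample on both sides. So it is an isomorphism. The maps from $\operatorname{Sym}\mathfrak h^*$ to $H^*(Y)=H^*(\mathcal B_e)$ and to $H^*(Y')=H^*(\mathcal B_{e'})$ therefore have the same kernel.

The top-degree part of the image is the Springer representation of the orbit with its trivial local system. This representation determines the orbit. So $e$ and $e'$ are conjugate. Theorems A and B now give necessity in (1) and (2).

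Sufficiency in (1) is clear. For (2), an element of the integral Weyl group makes $\lambda$ and $\nu$ simultaneously dominant, and they have the same stabilizer. The translation principle [BG] gives mutually inverse Harish-Chandra bimodules between $U(\mathfrak g)_\lambda$ and $U(\mathfrak g)_\nu$. Whittaker reduction of Harish-Chandra bimodules is monoidal [Gi]. It takes these to mutually inverse bimodules between $U(\mathfrak g,e)_\lambda$ and $U(\mathfrak g,e)_\nu$. ∎

*Proof of Corollary D.* Here $X=(\mathfrak h\oplus\mathfrak h^*)/S_n$, and $Y$ is the Hilbert scheme of $n$ points in the plane with centre of mass $0$. We have $\Lambda=\mathbb Z\,c_1(\mathcal O(1))$ and $W=\{\pm1\}$. The period of $B_c$ is $\pm(c+\frac12)$ [Lo1, Proposition 3.17]. Any automorphism of $X$ acts on $\Lambda$ by $\pm1$. Theorems A and B give (1), and the necessity in (2) for $B_c$.

The algebra $H_c$ is Morita equivalent to $B_c$ unless $c\in(-1,0)$ is rational with denominator at most $n$ [BE]. Since $H_c\cong H_{-c}$, every $H_c$ is Morita equivalent to $B_c$ or to $B_{-c}$. This gives the necessity for $H_c$. Under the stated hypothesis, $\pm c+\mathbb Z$ contains none of these exceptional values. The shift functors then give the converse; see [BEG] and [T2]. ∎
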